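\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newcommand{\define}[1]{\textbf{#1}}
\newcommand{\dist}{\mathsf{d}}

\title{Growth tightness for free Burnside groups of large odd exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, with respect to any finite generating set, every proper quotient of a free Burnside group of large odd exponent has a strictly smaller exponential growth rate than the group itself. The same holds for each of its infinite finitely generated subgroups.
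\end{abstract}

\section{Introduction}

The \define{growth rate} of a group $G$ with respect to a finite generating set $S$ is
\[
\omega(G,S)=\lim_{k\to\infty}\#\{g\in G:|g|_S\le k\}^{1/k}
\]
where $|g|_S$ is the word length of $g$. Passing to a quotient, generated by the image of $S$, cannot increase the growth rate. The pair $(G,S)$ is \define{growth tight} if
\begin{equation}\label{eqn:tight}
\omega(G/N,S)<\omega(G,S)
\end{equation}
for every infinite normal subgroup $N$. Grigorchuk and de la Harpe \cite{GH} introduced this property in connection with the Hopf property.

This paper concerns growth tightness in groups of bounded exponent. The \define{free Burnside group} $B(m,n)$ is the quotient of the free group of rank $m$ by the subgroup generated by all $n$th powers. We prove the following.

\begin{theorem}\label{thm:main}
There is $n_0$ with the following property. Fix $m\ge2$ and an odd $n\ge n_0$. Let $G$ be an infinite finitely generated subgroup of $B(m,n)$ and let $S$ be any finite generating set of $G$. Then \eqref{eqn:tight} holds for every non-trivial normal subgroup $N$ of $G$. In particular, $B(m,n)$ is growth tight with respect to every finite generating set.
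\end{theorem}

Taking $n$ large and odd gives us Ol'shanskii's theory of graded diagrams \cite{Ol} and ensures that non-trivial elements have finite centralizers. There are many quotients to consider, since every countable group of exponent $n$ embeds in a quotient of $B(2,n)$ \cite{So}.

Growth tightness was established for free groups with a free basis in \cite{GH}, for free products and certain amalgams in \cite{Sa}, for non-elementary hyperbolic groups in \cite{AL}, and for various actions with contracting elements in \cite{Ya,ACT}. Recently Ding and Yang \cite{DY} proved it for all finite generating sets of all acylindrically hyperbolic groups. These results depend on elements of infinite order whose axes behave hyperbolically, so none of them applies to a torsion group. To our knowledge the question was open for $B(m,n)$, even with its free basis.

As for Burnside groups, Adian proved that they have exponential growth \cite{Ad1} and are non-amenable \cite{Ad2}. Uniform versions are due to Osin \cite{Os} and Atabekyan \cite{At}. Coulon \cite{Co} compared the growth rate of a torsion-free hyperbolic group with that of its periodic quotients, and Coulon and Steenbock \cite{CS} bounded from below the powers of an arbitrary finite subset. These lower bounds do not separate a Burnside group from its quotients, because they do not determine its growth rate exactly.

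Theorem~\ref{thm:main} is a special case of a result on Schreier graphs. A subgroup $H$ of $G$ is \define{confined} by a finite set $Q\subset G\setminus\{1\}$ if every conjugate of $H$ meets $Q$. Put
\[
\overline\omega(H\backslash G,S)=\limsup_{k\to\infty}\ \max_{v\in H\backslash G}\#\{vg:|g|_S\le k\}^{1/k}.
\]
This is at least the growth rate of the Schreier graph from any one vertex, and it equals $\omega(G/H,S)$ when $H$ is normal. The first part of the next theorem is the analogue for Burnside groups of \cite[Theorem~7.2]{DY}.

\begin{theorem}\label{thm:confined}
Let $G$ and $S$ be as in Theorem~\ref{thm:main}. For every finite $Q\subset G\setminus\{1\}$ there is $\omega_Q<\omega(G,S)$ such that $\overline\omega(H\backslash G,S)\le\omega_Q$ whenever $H$ is confined by $Q$. If no finite set confines $H$ then $\overline\omega(H\backslash G,S)=\omega(G,S)$.
\end{theorem}

As in \cite{Sa,Ya,ACT}, we produce many elements of $G$ by inserting elements of $N$ into words that are geodesic in $G/N$. The insertions are made so sparsely that the freedom in placing them outweighs the length they add; the same trade gives pressure gaps in symbolic dynamics \cite[Section~4]{CLR}. The difficulty is to show that different placements give enough different group elements. For this, sets of conjugates must expand. Ol'shanskii and Osin \cite{OO} obtained such expansion for specially constructed conjugators. Our conjugators are dictated by an arbitrary geodesic, so we need a statement about arbitrary subsets.

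\begin{theorem}\label{thm:sparse}
Fix $m\ge2$ and an odd $n\ge n_0$. Every infinite subset of $B(m,n)$ contains an infinite set $A$ such that
\[
\#\{(x,y)\in X\times Y:x^{-1}y\in A\}\le12(\#X+\#Y)
\]
for all finite $X,Y\subset B(m,n)$.
\end{theorem}

Sets satisfying a bound of this kind are the $L$-sets of Pisier \cite{Pi}. The basic example is a basis of a free group.

Section~\ref{sec:prelim} collects what we need from \cite{Ol} and draws some metric consequences. In Section~\ref{sec:zigzags} we study paths that run back and forth along copies of one long geodesic, and we prove Theorem~\ref{thm:sparse}. Theorems~\ref{thm:main} and \ref{thm:confined} are deduced in Section~\ref{sec:proof}. Section~\ref{sec:example} contains a group of exponent $n$ that is not growth tight and a consequence for the Hopf property.

\section{Preliminaries}\label{sec:prelim}

Write $B=B(m,n)$. Until Section~\ref{sec:proof}, the length $|g|$ and the distance $\dist$ refer to the Cayley graph of $B$ with respect to its free basis, on which $B$ acts from the left. For a path $q$ we write $|q|$ for its length and $\|q\|$ for the distance between its endpoints. We call $q$, and also its label, \define{$\lambda$-quasigeodesic} if $|u|\le\lambda\|u\|$ for every subpath $u$ of $q$. No additive error is allowed, so such a label is freely reduced.

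\subsection{The graded presentation}

We use the presentation of $B$ from \cite[Sections~18 and 19]{Ol}; see \cite[Section~3.1]{OO} for a summary. Its relators are the words $C^n$, where $C$ runs over certain words called \define{periods}. The \define{rank} of a period is its length. An equation holds \define{in rank $i$} if it follows from the relators whose periods have rank at most $i$. Each period of rank $r$ is simple in rank $r-1$ in the sense of \cite{Ol}.

The theory involves small parameters $\alpha>\beta>\gamma>\delta>\varepsilon>\zeta$, after which $n$ may be any sufficiently large odd number. We fix these parameters once and for all, with $\alpha<10^{-12}$. The phrase ``since $n$ is large'' always refers to a lower bound on $n$ that depends only on them. These finitely many bounds define $n_0$.

\begin{enumerate}[label=\textbf{A\arabic*}.,ref=\textbf{A\arabic*}]
\item\label{a:cent}
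The centralizer of a non-trivial element of $B$ is cyclic of order $n$, and every finite subgroup of $B$ is cyclic \cite[Theorems~19.5 and 19.6]{Ol}.
\item\label{a:conj}
Non-trivial conjugate elements $f,g\in B$ are conjugate by an element of length at most $(\frac12+\alpha)(|f|+|g|)$ \cite[Lemma~18.4]{Ol}.
\item\label{a:period}
Suppose $C$ is simple in rank $i$ and $Z_1C^kZ_2=C^k$ in rank $i$. If the words $Z_1,Z_2$ have total length less than $(\gamma(k-\frac{5}{6\delta}-1)-1)$ times the length of $C$, then both are equal in rank $i$ to powers of $C$ \cite[Lemma~18.7]{Ol}.
\end{enumerate}

\subsection{Diagrams}

By a \define{diagram} we mean a reduced disc diagram over this presentation, and by a \define{cell} we mean a cell of positive rank. A cell of rank $r$ has perimeter $nr$. As usual, paths along which we cut are made simple by $0$-refinement.

A \define{contiguity subdiagram} of a cell $\Pi$ to a boundary section $q$ is a quadrangle not containing $\Pi$, bounded by an arc of $\partial\Pi$, an arc of $q$, and two \define{side arcs}. Its \define{degree} is the proportion of $\partial\Pi$ taken up by the first arc. The precise definition, and that of a \define{smooth} section of rank $r$, are in \cite[Sections~14 and 15]{Ol}. We use only the properties below. They are stated there for A-maps, and they apply to our diagrams by \cite[Lemma~19.4]{Ol}.

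\begin{enumerate}[label=\textbf{D\arabic*}.,ref=\textbf{D\arabic*}]
\item\label{d:gamma}
Suppose a diagram has at least one cell and its boundary is divided into at most four sections. Then some cell has disjoint contiguity subdiagrams, at most one to each section, whose degrees sum to more than $1-\gamma$ \cite[Corollary~16.1]{Ol}.
\item\label{d:arcs}
In a contiguity subdiagram of degree $a$ of a cell of perimeter $P$, the side arcs are shorter than $\zeta P$ and the arc on the section has length at least $(a-2\beta)P$ \cite[Lemmas~15.3 and 15.4]{Ol}.
\item\label{d:smooth}
Let $q$ be a smooth section of rank $r$. Its label is freely reduced, and every path in the diagram with the same endpoints has length at least $(1-\beta)|q|$. Every contiguity subdiagram of a cell to $q$ has degree less than $\frac12+\alpha$. If the degree is at least $\varepsilon$ then the arc on $q$ is shorter than $(1+\gamma)r$ \cite[Section~15, Lemma~15.8 and Theorem~17.1]{Ol}.
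\item\label{d:examples}
Subpaths of smooth sections are smooth of the same rank in subdiagrams. An arc of a cell of rank $r$ is smooth of rank $r$ in any subdiagram that it borders and that omits the cell. In a diagram of rank at most $i$, a section labeled by a power of a word simple in rank $i$ is smooth \cite[Lemmas~15.1 and 19.5]{Ol}.
\item\label{d:perimeter}
A diagram containing a cell of perimeter $P$ has perimeter greater than $(1-\beta)P$ \cite[Corollary~17.1]{Ol}.
\end{enumerate}

By \ref{d:arcs}, going around the cell in either direction shows that the arc $q_0$ on the section satisfies
\begin{equation}\label{eqn:arc}
\|q_0\|\le(\min\{a,1-a\}+2\zeta)P.
\end{equation}

The next lemma and its corollary adapt \cite[Lemmas~17.3--17.5]{Ol} to quadrangles in which only one long side is smooth.

\begin{lemma}\label{lem:rung}
Let $\Delta$ be a diagram with boundary $p_1q_1p_2q_2$, where $q_1$ is smooth of rank $r$ and the label of $q_2$ is $30$-quasigeodesic. If
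\begin{equation}\label{eqn:long}
|q_1|+|q_2|>10^4(|p_1|+|p_2|)
\end{equation}
then a path of length at most $120r$ joins $q_1$ to $q_2$ in $\Delta$.
\end{lemma}
\begin{proof}
We induct on the number of cells. If there are none then the boundary label is freely trivial. The labels of $q_1$ and $q_2$ are reduced, so \eqref{eqn:long} forces a letter of one to cancel with a letter of the other. This gives a path of length zero.

Otherwise let $\Pi$ be a cell as in \ref{d:gamma}, with perimeter $P$. Let $a_1,a_2$ be its degrees to $q_1,q_2$ and let $b$ be the sum of its degrees to $p_1,p_2$. We have $a_1<\frac12+\alpha$ by \ref{d:smooth}. From \ref{d:arcs} and \eqref{eqn:arc} we get $a_2-2\beta\le30(1-a_2+2\zeta)$, so $a_2<0.97$.

If $b<0.02$ then $a_1>0.009$ and $a_2>0.4$. Now \ref{d:arcs} and \ref{d:smooth} give $(a_1-2\beta)P<(1+\gamma)r$, so $P<120r$. Two side arcs and at most half of $\partial\Pi$ form the required path.

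Suppose $b\ge0.02$, so that $P\le60(|p_1|+|p_2|)$. If $\Pi$ were contiguous to both $p_1$ and $p_2$, the endpoints of each $q_i$ would be joined by a path of length at most $|p_1|+|p_2|+P$. Then $|q_i|\le1830(|p_1|+|p_2|)$, against \eqref{eqn:long}. So we may assume that $\Pi$ is contiguous to $p_1$ and not to $p_2$.

Order the contiguity subdiagrams along $q_2p_1q_1$. The outer side arcs of the first and the last, together with the uncovered arc of $\partial\Pi$ between them, form a path $t$ with $|t|<(\gamma+2\zeta)P$. Cut along $t$ and discard the part containing $\Pi$. What remains is a quadrangle in which $p_1$ is replaced by $t$ together with whatever is left of $p_1$.

Let $p'$ be the discarded part of $p_1$. It contains the contiguity arc, so $P\le60|p'|$ and $|t|\le|p'|/2$. Thus $|p_1|$ has dropped by at least $|p'|/2$. The discarded part of each $q_i$ has its endpoints joined by a path of length at most $|p'|+P$, so its length is at most $1830|p'|$. Hence \eqref{eqn:long} still holds, and the inductive hypothesis applies.
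\end{proof}

From now on put $K=10^7$.

\begin{corollary}\label{cor:near}
Let $\Gamma$ be a contiguity subdiagram of a cell $\Pi$ of rank $r$ to a section whose label is $30$-quasigeodesic, and let $q_0$ be its arc on that section. Every vertex of $q_0$ that is more than $10^5\zeta nr$ from both ends of $q_0$, measured along $q_0$, is within $Kr$ of $\partial\Pi$.
\end{corollary}
\begin{proof}
By \ref{d:examples} the arc of $\partial\Pi$ is smooth of rank $r$ in $\Gamma$. Consider any quadrangle as in Lemma~\ref{lem:rung} with $|p_1|,|p_2|\le\rho$ and $|q_1|+|q_2|>5\cdot10^4\rho$, where $\rho\ge120r$. Transfer the first and last edges of the longer $q_i$ to the short sides and apply the lemma. The resulting path splits the quadrangle into two, each having a smaller value of $|q_1|+|q_2|$.

Since $n$ is large, $\zeta nr\ge120r$. Apply this splitting repeatedly to $\Gamma$, with $\rho=\zeta nr$ for pieces bounded by a side arc of $\Gamma$ and $\rho=120r$ for the others. We end with a row of quadrangles. The long sides of the first and last have length at most $10^5\zeta nr$. The others have long sides of length at most $6\cdot10^6r$ and short sides of length at most $120r$.
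\end{proof}

\subsection{Cycles}

A \define{cycle} of rank $r$ is a closed path $R$ in the Cayley graph that starts at some $x\in B$ and is labeled $C^n$ for a period $C$ of rank $r$. Its \define{rotation} is the element $xCx^{-1}$, which generates a group $E(R)$ of order $n$. The rotation advances each vertex of $R$ by $r$ steps along $R$. So if $y$ and $z$ lie within $\rho$ of $R$ and $b$ is the rotation, then
\begin{equation}\label{eqn:rotation}
\dist(z,bz)\le2\rho+r\qquad\text{and}\qquad\dist(y,E(R)z)\le2\rho+r.
\end{equation}

\begin{lemma}\label{lem:rigid}
There is an integer $K'\ge10K$, independent of $m$ and $n$, with the following property. Let $R$ be a cycle of rank $r$ and let $z_1,z_2$ be vertices within $10Kr$ of $R$ with
\[
K'r\le\dist(z_1,z_2)\le nr/100.
\]
If $g\in B$ moves each of $z_1,z_2$ by at most $10Kr$ then $g\in E(R)$.
\end{lemma}
\begin{proof}
Let $C$ be the period of $R$. We first check that the element $C^k$ has length at least $kr/4$ for $0\le k\le n/2$. If $k\le n/3$, a diagram between the word $C^k$ and a geodesic has rank less than $r$ by \ref{d:perimeter}. Then \ref{d:examples} and \ref{d:smooth} give $|C^k|\ge(1-\beta)kr$. For $n/3<k\le n/2$ the triangle inequality now gives $|C^k|\ge nr/7$.

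After translating, and exchanging $z_1$ with $z_2$ if necessary, we may assume that $R$ starts at $1$ and that $z_1,z_2$ are within $(10K+1)r$ of $1,C^k$ respectively, where $0\le k\le n/2$. Since $n$ is large, the hypothesis and the first paragraph give
\[
K'-20K-2\le k\le n/20.
\]
Let $Z_1,Z_2$ be shortest words for $g$ and $C^{-k}g^{-1}C^k$. Each has length at most $(30K+2)r$, and $Z_1C^kZ_2=C^k$. This relation is shorter than $(1-\beta)nr$, so it holds in rank $r-1$ by \ref{d:perimeter}. If $K'$ is large in terms of $K,\gamma,\delta$ then \ref{a:period} shows that $g$ is a power of $C$.
\end{proof}

\section{Zigzags}\label{sec:zigzags}

Put $\theta=1/(1000K')$. Fix a finite symmetric set $F\subset B\setminus\{1\}$. By \ref{a:cent} there is an integer $c\ge1$ with $|f|+|z|\le c$ whenever $f\in F$ and $z$ commutes with $f$. Say that $p\in B$ is \define{long for $F$} if $|p|\ge100c/\theta$. All but finitely many elements are long for $F$.

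Until Section~\ref{subsec:sparse} we fix such a $p$, put $\ell=|p|$, and choose a geodesic word $U$ for $p$. A \define{segment} is a path labeled $U$ or $U^{-1}$.

\begin{definition}
A \define{zigzag} is a sequence $\sigma_1,\dots,\sigma_t$ of segments whose labels alternate between $U$ and $U^{-1}$, such that $y^{-1}y'\in F$ whenever $y$ is the end of some $\sigma_i$ and $y'$ is the start of $\sigma_{i+1}$.
\end{definition}

\subsection{Tightening}

We begin at a single turn of a zigzag. With $y,y'$ as in the definition, put $g=y'y^{-1}$. Let $z(s)$ be the vertex of $\sigma_i$ at distance $s$ from $y$. Then $gz(s)$ is the vertex of $\sigma_{i+1}$ at distance $s$ from $y'$.

\begin{lemma}\label{lem:turn}
We have $s-c\le\dist(z(s),gz(s))\le2s+c$ for all $0\le s\le\ell$.
\end{lemma}
\begin{proof}
Put $f=y^{-1}y'$ and $u=y^{-1}z(s)$. The distance in question is $|u^{-1}fu|$, so the upper bound is clear. By \ref{a:conj} we have $u^{-1}fu=v^{-1}fv$ for some $v$ with $|v|\le|f|+|u^{-1}fu|$. As $uv^{-1}$ commutes with $f$, we get $s=|u|\le|uv^{-1}|+|v|\le c+|u^{-1}fu|$.
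\end{proof}

\begin{lemma}\label{lem:shortcut}
Let $\tau$ be a geodesic from $y$ to $y'$. The path $\sigma_i\tau\sigma_{i+1}$ has a subpath $v$ of length at most $13c$, containing $\tau$, whose replacement by a geodesic makes the whole path $6$-quasigeodesic.
\end{lemma}
\begin{proof}
Consider a subpath $v$ containing $\tau$ whose parts on the two segments have lengths $s\le s'$, in either order. The triangle inequality gives $\|v\|\ge s'-s-c$. Lemma~\ref{lem:turn}, applied at $s'$, gives $\|v\|\ge s-c$. Hence
\[
3\|v\|\ge s+s'-3c\ge|v|-4c.
\]
Choose $v$ to maximize $|v|-6\|v\|$. This quantity is at most $8c-|v|$, and comparison with $\tau$ shows that it is at least $-5c$. Thus $|v|\le13c$.

Replace $v$ by a geodesic $v'$ and let $u$ be a subpath of the result. If $u$ does not meet $v'$ then it is geodesic. Otherwise let $e\ge0$ be the length of their overlap. Their union corresponds to a subpath $v^*\supset v$ of the original path with
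\[
|v^*|=|v|+|u|-e\qquad\text{and}\qquad\|v^*\|\le\|v\|+\|u\|-e.
\]
The maximality of $v$ now gives $|u|\le6\|u\|$.
\end{proof}

Making this replacement at every turn produces the \define{tightened path} of the zigzag. It runs from the start of $\sigma_1$ to the end of $\sigma_t$. It consists of the segments, each trimmed by at most $13c$ at either end, separated by \define{shortcuts} of length at most $13c$.

A subpath of length at most $0.99\ell$ meets at most one shortcut and is therefore $6$-quasigeodesic. It follows from the triangle inequality that every subpath $u$ of a tightened path satisfies
\begin{equation}\label{eqn:local}
|u|\le1.02\ell\quad\Longrightarrow\quad|u|\le10\|u\|.
\end{equation}

\subsection{Aperiodic zigzags}

Zigzags can close up, because $B$ is a torsion group. We show that the only obstruction to their being quasigeodesic is a long stay near a large cycle.

\begin{definition}
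Given $\kappa>0$, a zigzag is \define{$\kappa$-aperiodic} if no cycle of rank $r\ge\theta\ell$ has $\kappa nr/\ell$ or more consecutive segments of the zigzag in its $2Kr$-neighborhood.
\end{definition}

\begin{lemma}\label{lem:shortarcs}
Let $q$ be a $30$-quasigeodesic subpath of the tightened path of a $\frac1{300}$-aperiodic zigzag. Suppose a diagram has a section with the same label as $q$. Then every contiguity subdiagram of a cell to this section with degree at least $\frac1{100}$ has an arc of length at most $1.02\ell$ on the section.
\end{lemma}
\begin{proof}
Suppose the arc $q_0$ is longer, and let $r$ be the rank of the cell. Map the diagram to the Cayley graph so that the section goes to $q$. The boundary of the cell goes to a cycle $R$ of rank $r$. By \ref{d:arcs} we have $|q_0|\ge nr/101$, so $10^5\zeta nr+1\le|q_0|/1000$. Corollary~\ref{cor:near} provides a subpath $u$ of $q$ that lies within $Kr$ of $R$ and satisfies
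\[
|u|\ge1.01\ell\qquad\text{and}\qquad|u|\ge nr/102.
\]

Assume first that $r\ge\theta\ell$. The path $u$ contains at least $|u|/(2\ell)-2$ consecutive trimmed segments. Since $n$ is large and $nr/\ell\ge\theta n$, this number is at least $nr/(300\ell)$. The corresponding segments lie within $Kr+13c\le2Kr$ of $R$, which contradicts aperiodicity.

Now assume that $r<\theta\ell$. As $|u|\ge1.01\ell$, the path $u$ contains a shortcut and extends at least $\ell/500$ beyond it on both sides. Define $g$ and $z(s)$ at this turn as before. Both $z(s)$ and $gz(s)$ lie within $Kr$ of $R$ whenever $13c\le s\le\ell/500$.

Let $b$ be the rotation of $R$. For such $s$ it moves $gz(s)$ by at most $(2K+1)r$, so $g^{-1}bg$ moves $z(s)$ by at most $(2K+1)r$. We have $K'r<\ell/1000$, and $K'\le n/100$ since $n$ is large. Lemma~\ref{lem:rigid} therefore applies to $z(13c)$ and $z(13c+K'r)$, and gives $g^{-1}bg\in\langle b\rangle$. So $\langle g,b\rangle$ is finite, and $g$ commutes with $b$ by \ref{a:cent}.

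The function $z\mapsto\dist(z,gz)$ is thus $E(R)$-invariant, and it is $2$-Lipschitz. By \eqref{eqn:rotation} it varies by at most $(4K+2)r<\ell/2000$ on the $Kr$-neighborhood of $R$. But by Lemma~\ref{lem:turn} it is at most $27c$ at $z(13c)$ and at least $\lfloor\ell/500\rfloor-c$ at $z(\lfloor\ell/500\rfloor)$. This is impossible because $p$ is long for $F$.
\end{proof}

\begin{proposition}\label{prop:escape}
The endpoints of a $\frac1{300}$-aperiodic zigzag with $t$ segments are at distance at least $t\ell/25$.
\end{proposition}
\begin{proof}
The tightened path has length at least $0.99t\ell$, so it is enough to show that it is $22$-quasigeodesic. If not, let $q$ be a shortest subpath with $|q|>22\|q\|$. Then $|q|>\ell$ by \eqref{eqn:local}, and deleting the last edge shows that
\[
\|q\|\ge\frac{|q|-1}{22}-1\ge\frac{|q|}{30}.
\]
So $q$ is $30$-quasigeodesic.

We prove that $|q'|\le22|w|$ in every diagram with boundary $q'w$ in which $q'$ carries the label of a subpath of $q$. Applied to $q$ and a geodesic, this is a contradiction. We induct on the number of cells. If there are none then $|q'|\le|w|$, because the label of $q'$ is reduced.

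Otherwise let $\Pi$ be a cell as in \ref{d:gamma}, with perimeter $P$. Let $a$ be its degree to $q'$ and let $q_0$ be the corresponding arc of $q'$. If there is no such subdiagram, take $a=0$ and $q_0$ empty. We claim that
\begin{equation}\label{eqn:dehn}
1-a>\tfrac1{12}\qquad\text{and}\qquad|q_0|\le11(1-a)P.
\end{equation}
When $a<\frac1{100}$ this follows from $|q_0|\le30(a+2\zeta)P$. When $a\ge\frac1{100}$, Lemma~\ref{lem:shortarcs} allows us to apply \eqref{eqn:local} to $q_0$. Together with \ref{d:arcs} and \eqref{eqn:arc} this gives
\[
(a-2\beta)P\le|q_0|\le10(1-a+2\zeta)P,
\]
and \eqref{eqn:dehn} follows again.

The degree of $\Pi$ to $w$ exceeds $1-a-\gamma$. Remove $\Pi$ and its contiguity subdiagrams. One or two diagrams remain, with boundaries $q_iw_i$, where the $q_i$ are the parts of $q'$ outside $q_0$. The paths $w_i$ are made of what is left of $w$, at most four side arcs, and the uncovered part of $\partial\Pi$. Hence
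\[
\sum_i|w_i|\le|w|-(1-a-\gamma-2\beta)P+(\gamma+4\zeta)P\le|w|-\tfrac12(1-a)P.
\]
By induction and \eqref{eqn:dehn} we get $|q'|\le22\sum_i|w_i|+11(1-a)P\le22|w|$.
\end{proof}

\subsection{Counting zigzags}

Next we show that a supply of zigzags which branches at every turn cannot be trapped in a finite set. The recursion in the proof is of the kind long used to count aperiodic words \cite{Ad1,Co,CS}. Cascioli \cite{Ca} runs such a count inside a finite set in order to reach a contradiction, as we do; see also the counting proof of non-amenability in \cite{CST}.

\begin{proposition}\label{prop:blocks}
Let $p$ be long for $F$ and let $X\subset B$ be finite and non-empty. Suppose that $X$ and $Xp$ are each partitioned into blocks, in such a way that $y^{-1}y'\in F$ for any two distinct elements $y,y'$ of a block. Then some block has at most two elements.
\end{proposition}
\begin{proof}
Suppose all blocks have at least three elements. Consider the segments from $x$ to $xp$ with $x\in X$, together with their reverses. To each of them assign two successors: segments of this family that have the opposite label and start at two other points of the block in which it ends. Fixing a first segment and following successors gives a binary tree of zigzags, all with endpoints in $X\cup Xp$.

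Call a zigzag in this tree \define{good} if it is $\frac1{600}$-aperiodic, and let $N_t$ be the number of good zigzags with $t$ segments. Since $n$ is large, $N_1=1$. We prove by induction that $N_t\ge\frac32N_{t-1}$. There are then arbitrarily long good zigzags, which contradicts Proposition~\ref{prop:escape} because $X\cup Xp$ is finite.

We first note that good zigzags spread apart. Suppose two of them have equally many segments and each has $j\ge1$ segments after the point where they branch. The reverse of one tail followed by the other tail is a zigzag with $2j$ segments. It is $\frac1{300}$-aperiodic, since at least half of any run of consecutive segments lies in one tail. By Proposition~\ref{prop:escape}, the ends $x,x'$ of the two good zigzags satisfy
\begin{equation}\label{eqn:spread}
\dist(x,x')\ge2j\ell/25.
\end{equation}

Now let $\sigma_1,\dots,\sigma_t$ be a zigzag in the tree that is not good although $\sigma_1,\dots,\sigma_{t-1}$ is. There is a cycle $R$ of rank $r\ge\theta\ell$ whose $2Kr$-neighborhood contains the last
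\[
s=\left\lceil\frac{nr}{600\ell}\right\rceil\ge\frac{\theta n}{600}
\]
segments. We count such zigzags for a fixed $s\le t$. Note that $s$ determines $r$ up to a factor of two, and that $r\le600s\ell/n$.

Fix the first $t-\lfloor s/2\rfloor$ segments. Let $z_1$ be the start of $\sigma_{t-s+1}$ and let $z_2$ be the end of $\sigma_{t-\lfloor s/2\rfloor}$. By Proposition~\ref{prop:escape}, and since $n$ is large,
\[
K'r\le\frac{s\ell}{50}\le\dist(z_1,z_2)\le2s\ell\le\frac{nr}{100}.
\]
Suppose $R'$ is the cycle of another such zigzag with the same $s$ and the same fixed segments. By \eqref{eqn:rotation} the rotation of $R'$ moves $z_1$ and $z_2$ by at most $2(4K+1)r\le10Kr$. Lemma~\ref{lem:rigid} gives $E(R')=E(R)$. The group $E(R)$ is therefore determined by the data we have fixed.

By \eqref{eqn:rotation} again, the end of $\sigma_{t-1}$ lies within $(4K+1)r\le3000Ks\ell/n$ of one of the $n$ points of $E(R)z_1$. If two candidates for $\sigma_1,\dots,\sigma_{t-1}$ end this close to the same point, then \eqref{eqn:spread} shows that they differ in at most their last $75000Ks/n\le s/10$ segments. So there are at most $n2^{s/10}$ candidates, each with two choices of $\sigma_t$.

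The inductive hypothesis gives $N_{t-\lfloor s/2\rfloor}\le2(2/3)^{s/2}N_{t-1}$, and $2^{1/10}(2/3)^{1/2}<0.9$. Therefore
\[
N_t\ge2N_{t-1}-\sum_{\theta n/600\le s\le t}2n\,2^{s/10}N_{t-\lfloor s/2\rfloor}
\ge\Bigl(2-4n\sum_{s\ge\theta n/600}0.9^s\Bigr)N_{t-1}.
\]
Since $n$ is large, the last factor in parentheses is at least $\frac32$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sparse}}\label{subsec:sparse}

Choose $a_1,a_2,\dots$ from the given infinite set as follows. Let $F_j$ consist of the non-trivial products of at most $3\cdot2^j$ factors from $\{a_1^{\pm1},\dots,a_{j-1}^{\pm1}\}$, and take $a_j$ long for $F_j$. In particular $a_j\notin F_j\cup\{1\}$, so the $a_j$ are distinct. Put $A=\{a_1,a_2,\dots\}$.

Fix finite sets $X,Y\subset B$ and let $V$ be their disjoint union. Join $x\in X$ to $y\in Y$ by an edge of color $j$ when $y=xa_j$. We must show that there are at most $12\#V$ edges. Let $\mathcal G_j$ be the graph on $V$ formed by the edges of color less than $j$. Call a component of $\mathcal G_j$ \define{small} if it has fewer than $2^j$ vertices, and let $t_j$ be the number of small components incident to an edge of color $j$.

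An edge of color $j$ cannot have both ends in one small component, as $a_j\notin F_j\cup\{1\}$. So each of these $t_j$ components merges with another, and $\mathcal G_{j+1}$ has at least $t_j/2$ fewer components than $\mathcal G_j$. This gives
\begin{equation}\label{eqn:merge}
\sum_jt_j\le2\#V.
\end{equation}

For fixed $j$ we partition $V$ into clusters. Each small component is a cluster. In the other components choose a maximal family of disjoint connected sets with exactly $2^j$ vertices. There are at most $2^{-j}\#V$ of these. Every remaining vertex is within distance $2^j$ of one of them in $\mathcal G_j$, and we add it to such a set. The resulting sets are the other clusters. Any two vertices of a cluster are within distance $3\cdot2^j$ in $\mathcal G_j$.

Split each cluster into its part in $X$ and its part in $Y$. Distinct elements $y,y'$ of one part satisfy $y^{-1}y'\in F_j$. Form a multigraph whose vertices are these parts and whose edges are the edges of color $j$. It has no subgraph of minimum degree at least three. Indeed, the endpoints in $X$ of the edges of such a subgraph would contradict Proposition~\ref{prop:blocks} with $p=a_j$.

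Repeatedly deleting a vertex of degree at most two, we see that the multigraph has at most twice as many edges as it has non-isolated vertices. So there are at most $4(2^{-j}\#V+t_j)$ edges of color $j$. Summing over $j$ and using \eqref{eqn:merge} gives at most $12\#V$ edges in all. \qed

\begin{corollary}\label{cor:expand}
For every $M\in\mathbb N$, every infinite subset of $B$ has a finite subset $A_0$ such that $\#(XA_0)\ge M\#X$ for all finite $X\subset B$.
\end{corollary}
\begin{proof}
Let $A_0$ consist of $24M$ elements of the set $A$ from Theorem~\ref{thm:sparse}. Taking $Y=XA_0$ gives $24M\#X\le12(\#X+\#Y)\le24\#Y$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

A non-trivial normal subgroup is confined by any one of its non-trivial elements, so Theorem~\ref{thm:main} follows from Theorem~\ref{thm:confined}. We prove the latter. Fix $G$ and $S$ and write $\omega=\omega(G,S)$. Corollary~\ref{cor:expand} gives a finite $A_0\subset G$ with $\#A_0^k\ge2^k$ for all $k$, so $\omega>1$.

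\subsection{Conjugates along a path}

\begin{lemma}\label{lem:window}
For every finite $Q\subset G\setminus\{1\}$ and every $M\in\mathbb N$ there is $L\in\mathbb N$ with the following property. If $u_1,\dots,u_L\in G$ are distinct with $|u_i|_S\le i$, and $h_1,\dots,h_L\in Q$, then the set
\[
D=\{u_ih_iu_i^{-1}:1\le i\le L\}
\]
satisfies $\#(XD)\ge M\#X$ for all finite $X\subset G$.
\end{lemma}
\begin{proof}
The finite sequences $(u_i,h_i)$ for which the conclusion fails are closed under taking initial parts, and there are finitely many of each length. If no $L$ works then K\"onig's lemma gives an infinite sequence all of whose initial parts fail. By \ref{a:cent}, each element of $G$ equals $u_ih_iu_i^{-1}$ for at most $n\#Q$ indices $i$. These conjugates therefore form an infinite set. The finite subset given by Corollary~\ref{cor:expand} occurs within some initial part, which is a contradiction.
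\end{proof}

\subsection{Proof of Theorem~\ref{thm:confined}}

Let $\rho$ be the largest $S$-length of an element of $Q$. Choose an integer $M\ge2\omega^\rho$ and let $L$ be given by Lemma~\ref{lem:window}. Suppose $H$ is confined by $Q$. This means that every vertex of $H\backslash G$ is fixed by some element of $Q$.

Take vertices $v,v'$ at distance $k$ in the Schreier graph and put $j=\lfloor k/L\rfloor$. Write the label of a geodesic from $v$ to $v'$ as $w_1\cdots w_jw'$, where each $w_i$ has length $L$. For a given $i$, the non-empty prefixes $u_1,\dots,u_L$ of $w_i$ represent distinct elements of $G$. For each $u_t$ choose $h_t\in Q$ fixing the vertex $vw_1\cdots w_{i-1}u_t$, and let $D_i$ be the resulting set of conjugates $u_th_tu_t^{-1}$.

Every element of $D_iw_i$ is obtained by inserting one $h_t$ into $w_i$, at a place where it reads a loop in the Schreier graph. So every element of
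\[
W(v')=D_1w_1D_2w_2\cdots D_jw_jw'
\]
carries $v$ to $v'$ and has $S$-length at most $k+\rho j$. Applying Lemma~\ref{lem:window} $j$ times gives $\#W(v')\ge M^j$. The sets $W(v')$ are disjoint for distinct $v'$. Hence the number of vertices at distance $k$ from $v$ is at most
\[
M^{-j}\,\#\{g\in G:|g|_S\le k+\rho j\}.
\]
This bound depends on neither $v$ nor $H$, and its $k$th root converges to
\[
\omega\left(\frac{\omega^\rho}{M}\right)^{1/L}\le2^{-1/L}\omega.
\]
Summing over spheres proves the first assertion with $\omega_Q=\max\{1,2^{-1/L}\omega\}<\omega$.

Finally, suppose no finite set confines $H$. For each $k$ some conjugate $g^{-1}Hg$ contains no non-trivial element of $S$-length at most $2k$. Then $u\mapsto Hgu$ is injective on the ball of radius $k$ in $G$. It follows that $\overline\omega(H\backslash G,S)=\omega$. \qed

\section{An example and the Hopf property}\label{sec:example}

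\subsection{An example}

Theorem~\ref{thm:main} does not extend to all non-amenable groups of exponent $n$.

\begin{example}
Let $S$ be a finite generating set of $B$, and generate $B\times B$ by the union of $S\times\{1\}$ and $\{1\}\times S$. If $b_k$ is the size of the ball of radius $k$ in $B$, then the ball of radius $k$ in $B\times B$ has at most $\sum_{i=0}^kb_ib_{k-i}$ elements. So $B\times B$ has the same growth rate as its quotient $B$. Here Lemma~\ref{lem:window} fails, because a path in one factor centralizes the other factor.
\end{example}

\subsection{The Hopf property}

A group is \define{Hopfian} if all of its surjective endomorphisms are injective. By the observation of \cite{GH} that motivated growth tightness, Theorem~\ref{thm:main} reduces this property to the existence of a generating set of least growth.

\begin{corollary}
Let $G$ be as in Theorem~\ref{thm:main}. Suppose that, for some $k$, one generating set minimizes the growth rate among all generating sets of $G$ with at most $k$ elements. Then $G$ is Hopfian.
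\end{corollary}
\begin{proof}
Let $S$ be such a set and let $\phi$ be a surjective endomorphism with kernel $N$. Then $\phi(S)$ generates $G$ and $\omega(G,\phi(S))=\omega(G/N,S)$. By minimality and Theorem~\ref{thm:main}, $N$ is trivial.
\end{proof}

We do not know whether this minimum is attained for $B(m,n)$.

\end{document}
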